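\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\DeclareMathOperator{\pv}{p.v.}
\DeclareMathOperator{\sign}{sign}
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}

\title[Non-planar solutions of non-local Allen-Cahn-type equations]{Non-planar monotone solutions of non-local\\ Allen-Cahn-type equations in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the conjecture of De~Giorgi fails in dimension~$N=5$ for equations
$$
\pv\int_{\R^N}\big(u(x)-u(y)\big)K(x-y)\,dy+W'(u(x))=0
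$$
whose kernel is comparable to that of the fractional Laplacian, for every~$s\in(1/2,1)$. The double-well potential~$W$ is a polynomial, and~$K$ differs from~$|z|^{-N-2s}$ by an arbitrarily small, smooth, compactly supported function. In dimension~$7$ we obtain counterexamples for every smooth, even, non-degenerate double-well potential, including the standard one, for which the unperturbed conjecture holds up to dimension~$8$. We also construct non-planar class~A minimizers in dimensions~$4$ and~$6$, respectively.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and description of the model}

This paper deals with the symmetry of phase transitions governed by the energy
$$
\E_K(u,\Omega):=\frac14\iint_{\R^{2N}\setminus(\R^N\setminus\Omega)^2}|u(x)-u(y)|^2K(x-y)\,dx\,dy+\int_\Omega W(u(x))\,dx .
$$
Its Euler-Lagrange equation is
\begin{equation}\label{eq}
L_Ku=W'(u),\qquad\mbox{where}\quad L_Ku(x):=\pv\int_{\R^N}\big(u(x+z)-u(x)\big)K(z)\,dz .
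\end{equation}
We fix~$s\in(1/2,1)$ once and for all, and we consider kernels of the form
\begin{equation}\label{K}\tag{K}
K(z)=c_K|z|^{-N-2s}+J(z),\qquad c_K>0,\quad 0\le J\in C^\infty_c(\R^N),\quad J(z)=J(-z).
\end{equation}
They lie between two positive multiples of~$|z|^{-N-2s}$. The potential~$W:\R\to[0,+\infty)$ is smooth and satisfies
\begin{equation}\label{W}\tag{W}
W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0,\qquad W(t)=W(-t)>0\quad\mbox{for }|t|<1 .
\end{equation}

For a much wider class of kernels, Cozzi and Passalacqua~\cite{CP16} proved that~\eqref{eq} has, in each direction, an increasing one-dimensional solution joining the wells, which is unique up to translations and minimizes the energy. The non-local form of De~Giorgi's conjecture~\cite{DG79} asks for a converse: in which dimensions must a bounded solution with~$\partial_{x_N}u>0$ be \emph{one-dimensional}, that is, a function of~$e\cdot x$ for some unit vector~$e$?

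\smallskip

For the Laplacian and~$W(u)=(1-u^2)^2/4$, the answer is~$N\le8$. See~\cite{GG98,AC00} for~$N\le3$, \cite{S09} for solutions with limits~$\pm1$, the recent preprint~\cite{O26} for the general case, and~\cite{dPKW11} for the counterexample in~$\R^9$. For the fractional Laplacian with~$s\ge1/2$, low dimensions were treated in~\cite{SV09,CS15,CC14,FS20}. Savin~\cite{S18} proved that, for~$s>1/2$ and general double-well potentials, minimizers are one-dimensional when~$N\le7$. The conjecture for the standard potential has now been established up to~$N=8$ in~\cite{GJL26a}. The range~$s<1/2$, which we do not consider, behaves differently: for small~$s$ the limiting fractional perimeter has a singular minimizing cone in~$\R^7$, see~\cite{P26}. For more general kernels, positive results in the plane can be found in~\cite{HRSV17,B17}. We know of no counterexample below dimension nine for an operator~$L_K$ of order larger than one.

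\smallskip

At large scales, an energy whose kernel has a finite first moment at infinity behaves like an anisotropic perimeter~\cite{AB98,C24}. For general elliptic anisotropic perimeters, Bernstein's theorem holds in ambient dimension at most four~\cite{Si77} and fails in dimension five~\cite{MY24}, and singular minimizers exist in~$\R^4$~\cite{M91}. The work closest to ours is that of Lu, Wang, Wei and Wu~\cite{LWWW26}, who deduced from this a counterexample in~$\R^5$ for a \emph{quasilinear} anisotropic Allen-Cahn equation; see~\cite{CLL26} for the positive result in~$\R^4$. In that equation the surface tension is a datum, and may be chosen freely. For the linear operator~$L_K$ it is the output of a one-dimensional variational problem, and it is far from arbitrary. For linear operators of second order, for instance, it is always a Euclidean norm, and the critical dimension does not change.

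We prove that, nevertheless, the conjecture fails for~$L_K$ in dimension five. This is the lowest dimension that the theory of anisotropic minimal graphs allows.

\section{Main results}

As in~\cite{CP16}, we call~$u$ a \emph{class~A minimizer} if, in every bounded domain~$\Omega$, its energy is finite and does not exceed that of any function equal to~$u$ outside~$\Omega$.

\begin{mainthm}\label{thm1}
Let~$s\in(1/2,1)$ and~$N\ge5$. There exist~$\tau>0$ and a kernel~$K=|z|^{-N-2s}+J$ satisfying~\eqref{K} such that, for
\begin{equation}\label{Wtau}
W(u)=(1-u^2)^2\big((1-9u^2)^2+\tau\big),
\end{equation}
equation~\eqref{eq} has a smooth solution~$u:\R^N\to(-1,1)$ with~$\partial_{x_N}u>0$ that is a class~A minimizer and is not one-dimensional. If~$N=4$, the same holds without the monotonicity. For any given~$j$, the norms~$\|J\|_{L^1}$ and~$\|J\|_{C^j}$ can be taken arbitrarily small.
\end{mainthm}

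With two more dimensions, the potential may be prescribed.

\begin{mainthm}\label{thm2}
Let~$s\in(1/2,1)$, $N\ge7$, and let~$W$ be any potential satisfying~\eqref{W}. There exists a kernel~$K=|z|^{-N-2s}+J$ satisfying~\eqref{K} such that~\eqref{eq} has a smooth solution~$u:\R^N\to(-1,1)$ with~$\partial_{x_N}u>0$ that is a class~A minimizer and is not one-dimensional. If~$N=6$, the same holds without the monotonicity. Again, $\|J\|_{L^1}$ and~$\|J\|_{C^j}$ can be taken arbitrarily small.
\end{mainthm}

\begin{rem}
The operator~$L_J$ has norm at most~$2\|J\|_{L^1}$ on every Lebesgue space. Thus the rigidity theorems of~\cite{S18} and~\cite{GJL26a} do not survive arbitrarily small perturbations of order zero, even linear and translation invariant ones that preserve the maximum principle. The support of~$J$, and hence the ellipticity ratio of~$K$, is large.
\end{rem}

\begin{rem}
We do not know whether our monotone solutions tend to~$\pm1$ as~$x_N\to\pm\infty$. We also leave open the case of the standard potential in dimensions five and six.
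\end{rem}

Both results follow from a general criterion. Let~$n=2m$ with~$m\ge2$, write~$x=(x',x'')\in\R^m\times\R^m$, and set~$x^*:=(x'',x')$. We say that a function is \emph{invariant} if it is unchanged by the action of~$O(m)\times O(m)$ and by~$x\mapsto x^*$.

Let~$K$ be an invariant kernel on~$\R^n$ satisfying~\eqref{K}. By~\cite[Theorem~1]{CP16}, for each~$p\in\R^n\setminus\{0\}$ there is a unique odd non-decreasing function~$U(\cdot,p)$, with limits~$\pm1$, such that~$U(p\cdot x,p)$ solves~\eqref{eq}. Denoting~$\partial_t$ by a prime, it satisfies
\begin{equation}\label{decay}
|U(t,p)-\sign t|\le C|t|^{-2s},\qquad 0<U'(t,p)\le C(1+|t|)^{-1-2s}.
\end{equation}
Moreover, it minimizes the one-dimensional energy
\begin{equation}\label{sigma}
\frac14\int_\R\int_{\R^n}|U(t+p\cdot z)-U(t)|^2K(z)\,dz\,dt+\int_\R W(U(t))\,dt
\end{equation}
under compactly supported perturbations and hence, by density, under bounded perturbations in~$H^s(\R)$. The minimum value~$\sigma(p)$ is the \emph{surface tension}. It is invariant and positively homogeneous of degree one, so that
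$$
\sigma(p)=|p''|\,\varphi\big(|p'|/|p''|\big),\qquad\mbox{with}\quad\varphi(\kappa)=\kappa\varphi(1/\kappa).
$$
We call~$\varphi$ the \emph{profile} of~$\sigma$, and we always write
$$
X:=\varphi',\qquad Y:=\varphi-\kappa\varphi' .
$$

\begin{defi}\label{leaf}
A \emph{strict leaf} for~$\varphi$ is a smooth even function~$f$, with~$f(\alpha)>\alpha$ and~$f'(\alpha)\ge0$ for~$\alpha\ge0$, which has the following properties for some~$\gamma\in(0,n-2)$ and~$c>0$. For~$\alpha\ge1$ and all~$j\ge0$,
$$
f(\alpha)-\alpha\ge c\,\alpha^{-\gamma},\qquad|\partial_\alpha^j(f(\alpha)-\alpha)|\le C_j\alpha^{-\gamma-j},
$$
and, for~$\alpha>0$,
\begin{equation}\label{H}
H[f]:=\varphi''(f')f''+(m-1)\Big(\frac{X(f')}{\alpha}-\frac{Y(f')}{f}\Big)\le-c\,(1+\alpha)^{-2-\gamma}.
\end{equation}
\end{defi}

The quantity~$H[f]$ is the anisotropic mean curvature of~$\{|x''|=f(|x'|)\}$, a hypersurface asymptotic to the cone~$\mathscr C:=\{|x'|=|x''|\}$.

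\begin{mainthm}\label{thm3}
Let~$N>n=2m$ and assume~\eqref{K} and~\eqref{W}. Suppose that~$K$ is invariant in its first~$n$ variables, and let~$\bar K$ be its integral over the remaining ones. If the surface tension of~$(\bar K,W)$ admits a strict leaf, then:
\begin{itemize}
\item[(i)] $\E_K$ has a smooth class~A minimizer~$u:\R^N\to(-1,1)$, with~$\partial_{x_N}u>0$, that is not one-dimensional;
\item[(ii)] $\E_{\bar K}$ has a smooth class~A minimizer~$\bar u:\R^n\to(-1,1)$ that is not one-dimensional.
\end{itemize}
\end{mainthm}

The outline of the proof of Theorem~\ref{thm3} comes from the local theory. We trap minimizers near a cone with barriers, in the spirit of~\cite{LWW17}, and then add one variable by a variant of the argument of Jerison and Monneau~\cite{JM04}. The barriers contain a corrector of a kind familiar from front propagation~\cite{BS98}.

The main point is then to produce a surface tension with a strict leaf. A weak perturbation~$J$ of long range contributes a term~$\int|p\cdot z|J(z)\,dz$ to~$\sigma$. Such terms suffice in~$\R^6$. In~$\R^4$ the natural choice, with~$J$ concentrated on~$\mathscr C$, turns out to be exactly critical. To cross the threshold we use the potential~\eqref{Wtau}. It splits the layer into three steps whose mutual distance depends on the direction, and this adds to~$\sigma$ a term of a different nature.

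\smallskip

Section~\ref{aux} contains the auxiliary results. Theorems~\ref{thm3}, \ref{thm1} and~\ref{thm2} are proved in Sections~\ref{sec3}, \ref{sec1} and~\ref{sec2}, respectively.

\section{Auxiliary results}\label{aux}

Truncation at~$\pm1$ does not increase the energy, so the values of~$W$ outside~$[-1,1]$ are irrelevant. We modify them so that~$W$ is even, $W''$ is bounded, and
\begin{equation}\label{wells}
W''(t)\ge c_0>0\qquad\mbox{for }|t|\ge1-\delta_0,
\end{equation}
with~$\delta_0\in(0,1)$. We write~$L$ for~$L_K$, and~$a\asymp b$ when~$a/b$ lies between two positive constants.

\subsection{Linear equations}

We use three standard facts, valid for kernels satisfying~\eqref{K} in any dimension~$d$.

\emph{Regularity.} The kernel of~$((-\Delta)^s+1)^{-1}$ and its gradient are integrable and are~$O(|x|^{-d-2s})$ at infinity (see e.g.~\cite[Lemma~2.1]{GJL26b}). Hence, if~$u$ and~$Lu$ are~$O((1+|x|)^{-b})$ with~$0\le b\le2s$, then so is~$\nabla u$. In particular, bounded solutions of the semilinear equations below have bounded derivatives of all orders.

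\emph{Maximum principles.} If~$u$ is bounded in~$C^2$ and~$Lu\le qu$ on~$\{u<0\}$, with~$\inf_{\{u<0\}}q>0$, then~$u\ge0$. If~$u\ge0$ vanishes at a point where~$Lu\le0$, then~$u\equiv0$.

\emph{Weights.} For~$0\le b\le2s$ and~$T\ge1$, the function~$\omega_T:=(T^2+|x|^2)^{-b/2}$ satisfies~$|L\omega_T|\le CT^{-2s}\omega_T$. Consequently, if~$q$ is bounded and continuous and~$\inf q>0$, then~$L-q$ has a bounded inverse on the space of continuous functions that are~$O((1+|x|)^{-b})$.

\subsection{Planar layers}

Put~$\omega(t):=(1+|t|)^{-2s}$ and
$$
L_p\phi(t):=\pv\int_{\R^n}\big(\phi(t+p\cdot z)-\phi(t)\big)K(z)\,dz,\qquad\LL_p:=L_p-W''(U(\cdot,p)).
$$

\begin{lem}\label{liou}
Let~$\mu\ge0$ and let~$\phi$ be a bounded solution of~$L\phi=\big(W''(U(p\cdot x,p))+\mu\big)\phi$ in~$\R^n$ that vanishes on~$p^\perp$. Then~$\phi\equiv0$.
\end{lem}

\begin{proof}
Take~$T$ with~$U(T,p)\ge1-\delta_0$, and let~$M\ge0$ be the supremum of~$\phi/U'$ on~$\{|p\cdot x|\le T\}$. As~$MU'$ is a supersolution, the maximum principle gives~$\phi\le MU'$ everywhere. A limit of translates of~$\phi$ along~$p^\perp$ touches~$MU'$, and therefore coincides with it. This limit vanishes on~$p^\perp$, so~$M=0$. The same applies to~$-\phi$.
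\end{proof}

\begin{lem}\label{smooth}
The function~$U$ is smooth in~$(t,p)$, and all derivatives of positive order are~$O(\omega(t))$, locally uniformly in~$p$. If~$g(t,p)$ and its derivatives are bounded, locally uniformly in~$p$, and~$\int gU'\,dt=0$, then~$\LL_p\psi=g$ has a unique bounded solution with~$\psi(0,p)=0$. This solution has the same regularity as~$g$.
\end{lem}

\begin{proof}
On bounded continuous functions, $\LL_p$ is a relatively compact perturbation of the invertible operator~$L_p-W''(1)$, so it has index zero. By Lemma~\ref{liou}, its kernel is spanned by~$U'$. Its range is contained in~$\{\int gU'=0\}$, and thus equals this hyperplane.

For~$j\ge1$, let~$\mathcal Y_j$ be the space of odd~$C^j$ functions whose derivatives of orders~$0,\dots,j$ are~$O(\omega)$. If~$g\in\mathcal Y_j$, then~$\LL_p\psi=g$ has a unique odd bounded solution. It is~$O(\omega)$ by the maximum principle outside a large interval, and it belongs to~$\mathcal Y_j$ by regularity.

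Now~$L_p\phi=-c|p|^{2s}(-\partial_t^2)^s\phi+J_p*\phi-\|J\|_{L^1}\phi$, where~$J_p\in C_c^\infty(\R)$ depends smoothly on~$p$. So the layer equation reads
$$
U=\big((-\partial_t^2)^s+1\big)^{-1}\Big(U+\frac{J_p*U-\|J\|_{L^1}U-W'(U)}{c|p|^{2s}}\Big).
$$
By~\eqref{decay} and regularity, this is a smooth equation for~$p$ and~$U-U(\cdot,p_0)\in\mathcal Y_j$. Its linearization is invertible by what we have just seen, and the implicit function theorem applies. The resulting solutions are increasing on a large interval by continuity, and elsewhere by the maximum principle. By uniqueness they coincide with~$U(\cdot,p)$.

The last assertion follows by rewriting in the same way the invertible system~$\LL_p\psi+a=g$, $\psi(0)=0$, whose unknowns are the function~$\psi$ and the constant~$a$.
\end{proof}

\subsection{The surface tension}

For a symmetric matrix~$B$, we define
\begin{equation}\label{G}
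G(t,p,B):=\pv\int_{\R^n}\Big(\frac12U'(t+p\cdot z,p)\,Bz\cdot z+\nabla_pU(t+p\cdot z,p)\cdot Bz\Big)K(z)\,dz .
\end{equation}
Since~$\omega$ is integrable, we have
\begin{equation}\label{slab}
\int_{B_R}\omega(t+p\cdot z)\,dz\le CR^{n-1}.
\end{equation}
Summing over dyadic shells, we see that~$G$ is smooth with bounded derivatives. Splitting the integral at~$|z|=|t|/(2|p|)$, we also get
\begin{equation}\label{Gdecay}
|G(t,p,B)|\le C|B|(1+|t|)^{1-2s}.
\end{equation}

\begin{lem}\label{hess}
The function~$\sigma$ is smooth away from the origin, and
\begin{equation}\label{proj}
\int_\R G(t,p,B)\,U'(t,p)\,dt=D^2\sigma(p):B .
\end{equation}
Moreover, if~$|p|=1$ and~$\xi\in\R^n$, then
\begin{equation}\label{var}
D^2\sigma(p)\xi\cdot\xi\ge\frac12\iint_{\R^2}U'(t)U'(\bar t)\,\inf_{a\in\R}\int_{\{p\cdot z=\bar t-t\}}(\xi\cdot z-a)^2K(z)\,d\mathcal H^{n-1}(z)\,dt\,d\bar t .
\end{equation}
In particular, $\sigma$ is convex and~$\varphi''>0$.
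\end{lem}

\begin{proof}
Set~$\phi:=\xi\cdot\nabla_pU$ and
$$
g(t):=\pv\int U'(t+p\cdot z)\,(\xi\cdot z)K(z)\,dz,\qquad I:=\iint U'(t)U'(t+p\cdot z)(\xi\cdot z)^2K(z)\,dz\,dt .
$$
Differentiating the layer equation gives~$\LL_p\phi=-g$. The second derivative of~$h\mapsto\int|U(t+h)-U(t)|^2dt$ is~$2\int U'(t)U'(t+h)\,dt$. By Lemma~\ref{smooth} and~\eqref{slab}, we may differentiate~\eqref{sigma} under the integral sign. As~$U$ is a critical point, we find
$$
D^2\sigma(p)\xi\cdot\xi=\frac I2-\int g\phi=\frac I2-2\int g\phi-\int\phi\,\LL_p\phi .
$$
Since~$K$ is even, the middle expression is the left-hand side of~\eqref{proj} for~$B=\xi\otimes\xi$. This proves~\eqref{proj}.

The last expression is continuous with respect to~$\phi\in H^1(\R)$. For~$\phi=-SU'$ with~$S\in C_c^\infty(\R)$, expanding the square and using~$\LL_pU'=0$ shows that it equals
$$
\frac12\iint U'(t)U'(t+p\cdot z)\big(\xi\cdot z-S(t+p\cdot z)+S(t)\big)^2K(z)\,dz\,dt .
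$$
These functions~$\phi$ are dense, and~\eqref{var} follows.
\end{proof}

Next we compute the effect of a weak interaction of long range. Given an invariant function~$0\le J\in C_c^\infty(\R^n)$ and~$c_K>0$, let
\begin{equation}\label{Kell}
K_\ell(z):=c_K|z|^{-n-2s}+\ell^{-n-\frac12}J(z/\ell),\qquad Z_J(p,h):=\int(|p\cdot z|-h)_+J(z)\,dz,
\end{equation}
and~$Z_J(p):=Z_J(p,0)$. The perturbation in~$K_\ell$ tends to zero in~$L^1$ and in every~$C^j$ as~$\ell\to+\infty$.

\begin{prop}\label{limit}
Let~$\sigma_\ell$ be the surface tension of~$K_\ell$, divided by~$\sqrt\ell$. As~$\ell\to+\infty$, the following statements hold uniformly on the unit sphere.
\begin{itemize}
\item[(i)] If~$W$ is fixed, then~$\sigma_\ell\to Z_J$ and~$D^2\sigma_\ell\ge D^2Z_J-o(1)$.
\item[(ii)] If~$W$ is given by~\eqref{Wtau} with~$\tau=9\varepsilon/(32\sqrt\ell)$ and~$\varepsilon>0$ fixed, then
$$
9\sigma_\ell(p)\to3Z_J(p)+\min_{h\ge0}\big\{4\varepsilon h+4Z_J(p,h)+2Z_J(p,2h)\big\}\quad\mbox{and}\quad9D^2\sigma_\ell\ge3D^2Z_J-o(1).
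$$
\end{itemize}
\end{prop}

\begin{proof}
We prove~(ii). In terms of~$u(t):=U(\ell t)$, the energy~\eqref{sigma} divided by~$\sqrt\ell$ is the sum of
\begin{equation}\label{macro}
\frac14\iint|u(t+p\cdot z)-u(t)|^2J(z)\,dz\,dt+\frac{9\varepsilon}{32}\int(1-u^2)^2\,dt
\end{equation}
and two non-negative terms. These are~$\sqrt\ell\int(1-u^2)^2(1-9u^2)^2dt$ and the contribution of the singular kernel.

Let~$u_h$ be the staircase from~$-1$ to~$1$ with jumps of size~$2/3$ at~$-h$, $0$ and~$h$. Then
$$
\int|u_h(t+y)-u_h(t)|^2dt=\frac49\big(3|y|+4(|y|-h)_++2(|y|-2h)_+\big),
$$
so nine times~\eqref{macro} equals~$3Z_J(p)+4\varepsilon h+4Z_J(p,h)+2Z_J(p,2h)$ at~$u_h$. If we replace each jump by an affine transition of length~$1/\ell$, the two other terms are~$O(\ell^{-1/2})$, because~$s>1/2$. This gives the upper bound for~$\sigma_\ell$.

Let now~$p_\ell\to p$ on the unit sphere. Up to a subsequence, the odd monotone functions~$U(\ell t,p_\ell)$ converge pointwise to some~$u$. By the upper bound, $u$ takes values in~$\{\pm1,\pm1/3\}$ almost everywhere and~$\int(1-u^2)^2<+\infty$. Thus~$u=u_h$ for some~$h\ge0$, and Fatou's lemma gives the lower bound.

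Finally, we keep only the smooth part of the kernel in~\eqref{var} and rescale. The function
$$
V(h,p,\xi):=\inf_a\int_{\{p\cdot z=h\}}(\xi\cdot z-a)^2J\,d\mathcal H^{n-1}
$$
is continuous and non-negative. Since~$J$ is even, $2V(0,p,\xi)=D^2Z_J(p)\xi\cdot\xi$. The measure~$u_h'\otimes u_h'$ gives mass at least~$4/3$ to the diagonal. Hence~$\liminf D^2\sigma_\ell(p_\ell)\ge\frac13D^2Z_J(p)$.

The proof of~(i) is the same, with a single jump of size~$2$.
\end{proof}

\subsection{A criterion for the existence of strict leaves}

We describe a leaf by giving~$\lambda=\alpha/f$ as a function of the slope~$\kappa=f'$. For a profile~$\varphi$, set
\begin{equation}\label{N}
\NN[\lambda]:=(m-1)(\lambda Y-X)\lambda'-\varphi''\lambda(1-\lambda\kappa),\qquad E:=1-\frac XY .
\end{equation}
If~$\varphi$ is~$C^1$, its symmetry gives~$X(1)=Y(1)=\varphi(1)/2$, and therefore
\begin{equation}\label{YE}
YE=Y-X=\int_\kappa^1(1+t)\varphi''(t)\,dt .
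\end{equation}
Let~$a\in(0,1)$. Since~$E'=-\varphi''\varphi/Y^2$, we have
\begin{equation}\label{trap}
\NN[1-aE]\ge\varphi''E\Big((m-1)a(1-a)\frac\varphi Y-a-\frac{1-\kappa}E\Big).
\end{equation}
The first two terms in the bracket tend to~$q_a:=2(m-1)a(1-a)-a$ as~$\kappa\to1$.

\begin{lem}\label{crit}
Let~$\varphi_j$ be profiles of surface tensions, converging uniformly on~$[0,1]$ to~$\varphi\in C^1([0,1])\cap C^\infty([0,1))$, with~$\varphi'(0)=0$, $\varphi'(1)=\varphi(1)/2$ and~$\varphi''>0$. Assume that, for some~$a$ with~$q_a>0$:
\begin{itemize}
\item[(a)] $\liminf_{j\to\infty,\ \kappa\to1^-}\varphi_j''(\kappa)>\varphi(1)/(4q_a)$;
\item[(b)] for some~$\kappa_1<1$ arbitrarily close to~$1$, there is a continuous, piecewise smooth function~$\lambda$ on~$[0,\kappa_1]$ such that, relative to~$\varphi$ and for some~$c>0$,
$$
\lambda(0)=0,\qquad\lambda Y-X\ge c\kappa,\qquad\NN[\lambda]\ge c\kappa,\qquad\lambda(\kappa_1)<1-aE(\kappa_1).
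$$
\end{itemize}
Then~$\varphi_j$ admits a strict leaf for all large~$j$.
\end{lem}

\begin{proof}
By convexity, $X_j\to X$ and~$Y_j\to Y$ uniformly on~$[0,1]$. By~(a) and~\eqref{YE}, we can fix~$\kappa_1$ as in~(b) so that, for large~$j$, the bracket in~\eqref{trap} for~$\varphi_j$ is bounded below by a positive constant on a fixed neighbourhood of~$[\kappa_1,1)$ in~$[0,1)$.

Take~$X$ as the independent variable. In the region~$\{X/Y<\lambda<1\}$, the inequality~$\NN[\lambda]>0$ becomes
\begin{equation}\label{ode}
\frac{d\lambda}{dX}>\frac{\lambda(1-\lambda\kappa)}{(m-1)(\lambda Y-X)} .
\end{equation}
Second derivatives no longer appear, and~$\kappa$ and~$Y$, as functions of~$X$, converge uniformly as~$j\to\infty$. Notice also that corners and upward jumps of a piecewise smooth solution of~\eqref{ode} can be smoothed without violating~\eqref{ode}.

By~(b), the slope~$c_*$ of~$\lambda$ at~$X=0$ satisfies~$(m-1)(c_*\varphi(0)-1)>1$. We use the function~$c'X$, with~$c'$ slightly smaller than~$c_*$, on a short initial interval. We then jump up to the function given by~(b), and at~$X(\kappa_1)$ we jump up to~$1-aE_j$. For large~$j$, each piece satisfies~\eqref{ode} relative to~$\varphi_j$. After smoothing, we obtain a diffeomorphism~$\lambda$ of~$[0,1]$, which is a smooth odd function of~$\kappa$ near~$0$ and satisfies~$\NN[\lambda]\ge c\kappa(1-\kappa)$ relative to~$\varphi_j$.

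Let~$\kappa(\cdot)$ be its inverse, and solve~$f'=\kappa(\alpha/f)$ with~$f(0)=1$. The solution is smooth and even, and~$\lambda=\alpha/f$ obeys
$$
\alpha\frac{d\lambda}{d\alpha}=\lambda\big(1-\lambda\kappa(\lambda)\big).
$$
Hence~$\lambda$ increases to~$1$ and~$1-\lambda\asymp\alpha^{-1-\gamma}$, where
$$
0<\gamma:=\kappa'(1)=\lim_{\kappa\to1}\frac{1-\kappa}{aE_j}<\frac{q_a}a<n-3 .
$$
The same equation gives the bounds on the derivatives of~$f-\alpha$. Finally, $f''=(1-\lambda\kappa)/(f\lambda')$, so that~$H[f]=-\NN[\lambda]/(f\lambda\lambda')$. This yields~\eqref{H}.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}\label{sec3}

Until Subsection~\ref{lift} we work in~$\R^n$, with~$L=L_{\bar K}$, and we write~$K$ for~$\bar K$. We set~$\alpha:=|x'|$, $\beta:=|x''|$ and~$\Gamma:=1+\sup|W''|$. We fix a radial cut-off~$\eta\in C_c^\infty(B_2,[0,1])$ equal to~$1$ on~$B_1$, and we put~$\eta_R:=\eta(\cdot/R)$. The letter~$\epsilon$ denotes a positive exponent that may decrease from line to line.

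\subsection{Curved layers}

Fix~$\chi\in C_c^\infty((1/2,2),[0,1])$ with~$\chi(t)=\chi(1/t)$ and~$\chi=1$ near~$1$. For a function~$F=F(\alpha)$, let~$d:=F(\alpha)-\beta$ and~$\chi_F:=\chi(\beta/F)$. Let~$B_F$ be the Hessian of~$d$ at the point~$(x',Fx''/\beta)$ of~$\{d=0\}$. We define
$$
A_F:=\sign d+\chi_F\big(U(d,\nabla d)-\sign d\big),\qquad G_F:=\chi_F\,G(d,\nabla d,B_F).
$$
A direct computation shows that
\begin{equation}\label{HB}
D^2\sigma(\nabla d):B_F=H[F].
\end{equation}
For the cone, that is, for~$F_0(\alpha):=\alpha$, we have
\begin{equation}\label{Gcone}
G(\cdot,\nabla d,B_{F_0})\equiv0 .
\end{equation}
Indeed, after a rotation we may suppose that~$x'/\alpha=x''/\beta$. Then~$z\mapsto-z^*$ preserves~$K$ and~$\nabla d$, and it changes the sign of~$B_{F_0}$.

\begin{lem}\label{exp}
Let~$r\ge1$. Suppose that~$F+\beta\asymp r$ and~$|D^j_{x'}F|\le C_jF^{1-j}$, for all~$j\ge1$, in a ball~$B_{cr}(x)$. Then, at the point~$x$,
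$$
LA_F-W'(A_F)=G_F+O\big(r^{-\frac12-s}\big).
$$
This remains true if~$A_F$ is changed by a bounded amount outside~$B_{cr}(x)$.
\end{lem}

\begin{proof}
The points at distance at least~$cr$ from~$x$ contribute~$O(r^{-2s})$, and~$2s>\frac12+s$. If~$|d(x)|\ge c'r$, then~$A_F-\sign d$ is~$O(r^{-2s})$ in~$C^2$ on a ball of radius comparable to~$r$. Since~$G_F=O(r^{-2s})$ by~\eqref{Gdecay}, the claim holds in this case.

We may therefore assume that~$\chi_F=1$ on~$B_{cr}(x)$, with~$c$ small. Let~$t$, $p$, $B$ be the values of~$d$, $\nabla d$, $D^2d$ at~$x$. The quantity to be computed is
$$
\pv\int\big(A_F(x+z)-U(t+p\cdot z,p)\big)K(z)\,dz .
$$
For~$|z|\le\sqrt r$, Taylor's formula and Lemma~\ref{smooth} show that the bracket differs from the one in~\eqref{G} by at most~$Cr^{-2}(|z|^2+|z|^4)\,\omega(t+p\cdot z)$. By~\eqref{slab}, this error contributes~$O(r^{-2}(\sqrt r)^{3-2s})=O(r^{-1/2-s})$.

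For~$\sqrt r\le|z|\le cr$, the bracket is bounded by~$Cr^{-1}|z|^2\int_0^1\omega(d_y(z))\,dy$, where~$d_y(z):=y\,d(x+z)+(1-y)(t+p\cdot z)$. The gradient of~$d_y$ is close to~$p$, so~\eqref{slab} holds for~$\omega(d_y)$ too. This region thus contributes~$O(r^{-1}(\sqrt r)^{1-2s})=O(r^{-1/2-s})$. The same bound holds for the part of~\eqref{G} with~$|z|\ge\sqrt r$.

Finally, $|B-B_F|\le C|t|r^{-2}$. By~\eqref{Gdecay}, replacing~$B$ with~$B_F$ costs~$O(r^{-2s})$.
\end{proof}

\subsection{An exact solution outside a ball}

Far from the origin, the error in Lemma~\ref{exp} is larger than the gain in~\eqref{H}. For this reason we shall build the barriers on top of an exact solution. We call a function \emph{odd} if it is~$O(m)\times O(m)$-invariant and changes sign under~$x\mapsto x^*$. Odd functions vanish on~$\mathscr C$. Let~$w_0:=(1-\eta)A_{F_0}$.

\begin{lem}\label{w}
There is an odd function~$w:\R^n\to[-1,1]$, with bounded derivatives of all orders, which solves~$Lw=W'(w)$ outside a ball. Moreover, $e:=w-w_0$ and its first two derivatives are~$O(|x|^{-1-\epsilon})$.
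\end{lem}

\begin{proof}
By Lemma~\ref{exp} and~\eqref{Gcone}, $Lw_0-W'(w_0)=O(|x|^{-1/2-s})$. Monotone iteration and the maximum principle give a unique bounded solution of~$Lw_1=W'(w_1)+\Gamma(w_1-w_0)$. It is odd, and~$w_1-w_0=O(|x|^{-1/2-s})$. We look for a solution~$w=w_1+\phi$ of
\begin{equation}\label{weq}
Lw=W'(w)+\Gamma\eta_R(w-w_0).
\end{equation}
Setting~$\mathcal M:=L-W''(w_1)-\Gamma\eta_R$, this means
\begin{equation}\label{fix}
\mathcal M\phi=\Gamma(\eta_R-1)(w_1-w_0)+\big(W'(w_1+\phi)-W'(w_1)-W''(w_1)\phi\big).
\end{equation}
Fix~$b\in(1,\frac12+s)$ and let~$\|\phi\|:=\sup(R+|x|)^b|\phi|$. We claim that~$\|\phi\|\le C\|(\mathcal M-\mu)\phi\|$ for odd~$\phi$ of finite norm, uniformly for~$\mu\in[0,\Gamma]$ and large~$R$.

Otherwise, take counterexamples~$\phi_j$ with~$R_j\to+\infty$, and points~$x_j$ at which half of the norm is attained. The functions~$\phi_j(x_j+y)/\phi_j(x_j)$ are bounded by~$C(1+|y|)^b$, and~$b<2s$. So, up to a subsequence, they converge to a non-zero solution of a limit equation. This solution is bounded by~$2$, since~$R_j\to+\infty$. If~$x_j$ stays bounded, or if its distance from~$\mathscr C$ diverges, the limit equation is~$L\phi=q\phi$ with~$\inf q>0$, which is impossible. In the remaining case we contradict Lemma~\ref{liou}, after a translation. The claim follows.

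As~$\mathcal M-\Gamma$ is invertible, so is~$\mathcal M$, with a bound independent of~$R$. The first term on the right of~\eqref{fix} has norm~$O(R^{b-1/2-s})$ and the second is quadratic. Hence~\eqref{fix} is solved by contraction for a large~$R$. The maximum principle applied to~\eqref{weq} gives~$|w|\le1$. The bounds on the derivatives of~$e$ follow by regularity and interpolation.
\end{proof}

\subsection{A family of supersolutions}

\begin{prop}\label{barrier}
There are~$\rho_0,c>0$ and bounded smooth functions~$v_\rho$, depending continuously on~$\rho\ge\rho_0$, such that
$$
Lv_\rho<W'(v_\rho)\ \mbox{ and }\ v_\rho\ge w\quad\mbox{in }\R^n,\qquad v_\rho>1\quad\mbox{in }B_{c\rho}.
$$
Moreover, $v_\rho\to-1$ along every ray from the origin contained in~$\{\alpha<\beta\}$.
\end{prop}

\begin{proof}
Let~$f$ be a strict leaf, and set
$$
F(\alpha):=\rho f(\alpha/\rho),\qquad r:=(\rho^2+|x|^2)^{1/2},\qquad\theta:=(\rho/r)^{1+\gamma}.
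$$
All constants below are independent of~$\rho$. Take~$\chi_1\in C_c^\infty((1/8,8))$ equal to~$1$ on~$[1/4,4]$, and a large constant~$M$. The map
$$
\Psi(x):=x+(1-\eta_{M\rho}(x))\,\chi_1(\beta/\alpha)\,(F(\alpha)-\alpha)\,(x'/\alpha,0)
$$
satisfies~$|D^j(\Psi-\mathrm{id})|\le C_j\theta r^{1-j}$, and it is a diffeomorphism if~$M$ is large. For~$|x|\ge2M\rho$, it sends the leaf~$\{d=0\}$ into~$\mathscr C$. We put
$$
\hat v:=A_F+(1-\eta_{M\rho})\,e\circ\Psi .
$$

\emph{Step 1.} We claim that
\begin{equation}\label{resid}
L\hat v-W'(\hat v)=G_F+O(\theta r^{-1-\epsilon}).
\end{equation}
Lemmas~\ref{exp} and~\ref{w} give this without the factor~$\theta$. That is enough for~$|x|\le8M\rho$, where~$\theta\asymp1$.

Fix~$x$ with~$|x|\ge8M\rho$, freeze~$r$ and~$\theta$ at~$x$, and let~$x_0:=\Psi(x)$. For~$t\in[0,t_0]$, with~$t_0$ small and fixed, consider in~$B_{r/2}(x)$
$$
\Psi_t:=\mathrm{id}+\frac t\theta(\Psi-\mathrm{id}),\qquad F_t:=F_0+\frac t\theta(F-F_0),\qquad\hat v_t:=A_{F_t}+e\circ\Psi_t .
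$$
Outside the sector~$\{1/4<\beta/\alpha<4\}$, we read~$A_{F_t}=\sign(\alpha-\beta)$ and~$G_{F_t}=0$. We have~$\theta\le t_0$ if~$M$ is large, and~$\hat v_0=w$, $\hat v_\theta=\hat v$. Let~$L'$ be the operator with kernel~$K\eta_{r/8}$, and define
$$
\mathcal R(t):=\big(L'\hat v_t-W'(\hat v_t)-G_{F_t}\big)\big(\Psi_t^{-1}(x_0)\big).
$$
By Lemmas~\ref{exp} and~\ref{w}, $|\mathcal R|\le Cr^{-1-\epsilon}$ on~$[0,t_0]$.

Furthermore, each derivative of~$\mathcal R$ is bounded independently of~$x$ and~$\rho$. To see this, change variables by~$\Psi_t$. The function~$\hat v_t\circ\Psi_t^{-1}$ depends on~$t$ only through the second argument of~$U$, so its~$t$-derivatives are bounded in~$C^2$. Similarly, the first argument of~$G$ does not depend on~$t$. Each~$t$-derivative of the transformed kernel is~$O(|z|^{-n-2s})$, and its odd part is~$O(|z|^{1-n-2s})$ near the origin. This gives the asserted bounds.

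Interpolating between~$\mathcal R$ and a derivative of high order, we obtain~$|\mathcal R'|\le Cr^{-1-\epsilon}$ with a smaller~$\epsilon$. Hence~$|\mathcal R(\theta)-\mathcal R(0)|\le C\theta r^{-1-\epsilon}$.

It remains to compare the tails. We change variables by~$\Psi$ and use~$|\hat v-w\circ\Psi|(y)\le C\theta(y)$. Since~$1+\gamma<n$, we get
$$
|(L-L')\hat v(x)-(L-L')w(x_0)|\le C\int_{\R^n}\frac{\theta(x)+\theta(y)}{(r+|y|)^{n+2s}}\,dy\le C\theta r^{-2s}.
$$
As~$Lw=W'(w)$ at~$x_0$ and~$G_{F_0}=0$, estimate~\eqref{resid} follows.

\emph{Step 2.} By~\eqref{proj}, the identity~$\int U'=2$ and Lemma~\ref{smooth}, there is a bounded function~$\psi(t,p,B)$, smooth in~$(t,p)$ and linear in~$B$, such that
$$
\LL_p\psi=\tfrac12D^2\sigma(p):B-G(\cdot,p,B),\qquad\psi(0,p,B)=0 .
$$
We define
$$
v_\rho:=\hat v+\zeta,\qquad\zeta(x):=V(d(x),x),\qquad V(t,x):=\chi_F\,\psi(t,\nabla d,B_F)+(1-\chi_F)\frac\theta r .
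$$
By~\eqref{Gcone}, $\psi$ vanishes on the data of the cone. Thus the bounds in Definition~\ref{leaf} give~$|\partial_t^iD_x^jV|\le C\theta r^{-1-j}$.

We now freeze the second argument of~$V$ and linearize~$d$. For~$|z|\le\sqrt r$, the even part in~$z$ of~$\zeta(x+z)-V(d(x)+\nabla d(x)\cdot z,x)$ is~$O(\theta r^{-2}|z|^2)$. For larger~$|z|$ we only use the size of~$V$ and the inequality~$2+\gamma<n$. We find
$$
L\zeta(x)=\big(L_{\nabla d(x)}V(\cdot,x)\big)(d(x))+O(\theta r^{-1-s}),
$$
where the main term is zero if~$\chi_F(x)=0$. Where~$\chi_F>0$ we have~$\hat v=U(d,\nabla d)+O(1/r)$, and where~$\chi_F<1$ we have~$\hat v=\pm1+O(1/r)$. Together with~\eqref{resid} and~\eqref{HB}, this gives
$$
Lv_\rho-W'(v_\rho)=\frac{\chi_F}2H[F]-(1-\chi_F)W''(1)\frac\theta r+O(\theta r^{-1-\epsilon}).
$$
By~\eqref{H} and scaling, $H[F]\le-c\theta/r$ on the support of~$\chi_F$. Hence~$v_\rho$ is a strict supersolution for large~$\rho$. In~$B_{c\rho}$ we have~$v_\rho=1+\theta/r>1$. The limit along rays is clear from the definition.

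\emph{Step 3.} We prove that~$v_\rho\ge w$. The set~$\Omega:=\{v_\rho<w\}$ does not meet~$B_{c\rho}$. So, in~$\Omega$, the function~$w$ is a solution, and~$v_\rho-A_F$ and~$w-A_{F_0}$ are~$O(1/\rho)$. Let~$d_0:=\alpha-\beta<d$ and fix a large~$T$.

Suppose that~$-T<d_0<d<T$ at some point. Then~$F(\alpha)-\alpha\asymp\theta r$ is at most~$2T$, which forces~$|x|\ge2M\rho$ for large~$\rho$. Therefore
$$
v_\rho-w\ge c_T\,\theta r-C\theta>0
$$
at that point. Consequently, each point of~$\Omega$ has~$d\ge T$ or~$d_0\le-T$. There~$v_\rho$ and~$w$ lie in the same half-line of~\eqref{wells}, and the maximum principle shows that~$\Omega$ is empty.
\end{proof}

We write~$v:=v_{\rho_0}$. The next estimate is independent of~$R$.

\begin{lem}\label{conf}
Let~$R>0$ and let~$u:\R^n\to[-1,1]$ solve
\begin{equation}\label{pen}
Lu=W'(u)+\Gamma(1-\eta_R)(u-w).
\end{equation}
Then~$-v(x^*)\le u(x)\le v(x)$ for every~$x$.
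\end{lem}

\begin{proof}
For large~$\rho$ we have~$v_\rho>u$ on~$\overline{B_{2R}}$. Suppose that~$v_\rho\ge u$ on~$\overline{B_{2R}}$ for some~$\rho\ge\rho_0$. Since~$v_\rho\ge w$, the function~$v_\rho$ is a strict supersolution of~\eqref{pen}. As~$W''+\Gamma\ge1$, the maximum principle gives~$v_\rho\ge u$ everywhere, and strictness excludes any contact point. We may therefore decrease~$\rho$ down to~$\rho_0$. The lower bound follows by considering~$-u(x^*)$.
\end{proof}

\subsection{Conclusion}\label{lift}

We return to~$\R^N$. All functions depend only on~$x\in\R^n$ and on~$y:=x_N$. Let~$U_*(y)$ be the odd layer of~$L_K$ in the direction~$e_N$.

\emph{Step 1.} For~$R>0$ and~$h\ge0$, consider the problem
\begin{equation}\label{penN}
L_Ku=W'(u)+\Gamma(1-\eta_R(x))(u-g_h),\qquad U_*(y-h)\le u\le U_*(y+h),
\end{equation}
where
$$
g_h(x,y):=\frac{1+w(x)}2\,U_*(y+h)+\frac{1-w(x)}2\,U_*(y-h).
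$$
The two bounds in~\eqref{penN} are a subsolution and a supersolution, so monotone iteration yields a solution.

Let~$u_1,u_2$ be two solutions. Let~$t_*\in[0,2h]$ be the least number such that~$u_1(x,y+t)\ge u_2(x,y)$ for all~$t\ge t_*$, and suppose that~$t_*>0$. By~\eqref{wells}, the maximum principle holds outside a large strip~$\{|y|\le T\}$. Hence~$u_1(x,y+t_*)-u_2(x,y)$ has infimum zero on this strip, since otherwise~$t_*$ could be decreased. Translating in~$x$ and passing to the limit, we obtain two ordered functions that touch, and so coincide. Their equations are then incompatible: $g_h(x,y+t_*)-g_h(x,y)$ is positive uniformly in~$x$, and no limit of translates of~$1-\eta_R$ vanishes identically. Thus~$t_*=0$.

It follows that~\eqref{penN} has a unique solution~$u_{R,h}$, and that it is non-decreasing in~$y$. The strong maximum principle gives~$\partial_yu_{R,h}>0$. By uniqueness, $u_{R,h}$ depends continuously on~$h$, is~$O(m)\times O(m)$-invariant, and satisfies
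\begin{equation}\label{sym}
u_{R,h}(x^*,-y)=-u_{R,h}(x,y).
\end{equation}

\emph{Step 2.} In the cylinder~$\{|x|<R\}$, the function~$u_{R,h}$ solves~\eqref{eq} and increases from~$-1$ to~$1$. Hence it minimizes~$\E_K$ in every smooth bounded subdomain of the cylinder. This is proved as in~\cite[Theorem~3]{CP16}: a different minimizer with the same exterior data would be touched inside the subdomain by a non-trivial vertical translate of~$u_{R,h}$, and the equation is needed only there. Therefore
\begin{equation}\label{Q}
-\frac12\int\phi\,L_K\phi+\int\big(W(u+\phi)-W(u)-W'(u)\phi\big)\ge0
\end{equation}
for~$u=u_{R,h}$ and every~$\phi\in C_c^\infty(\{|x|<R\})$. Inequality~\eqref{Q} passes to locally uniform limits. By truncation and density, an entire solution with values in~$[-1,1]$ that satisfies it for all~$\phi\in C_c^\infty$ is a class~A minimizer.

\emph{Step 3.} Let first~$h\to+\infty$ along a subsequence, and then~$y\to+\infty$. Since~$g_h\to w$ locally uniformly, we obtain a solution~$\bar u_R(x)$ of~\eqref{pen} that satisfies~\eqref{Q} in the cylinder.

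We test~\eqref{Q} with~$\phi(x)\xi(\tilde x/T)$, where~$\tilde x$ stands for the last~$N-n$ variables. We divide by~$T^{N-n}$, let~$T\to+\infty$, and then let~$\xi$ tend to the characteristic function of a unit cube. This gives~\eqref{Q} in~$B_R\subset\R^n$ for~$\bar u_R$ and~$\bar K$. So a subsequential limit~$\bar u$, as~$R\to+\infty$, is a class~A minimizer for~$\E_{\bar K}$.

By Lemma~\ref{conf}, $\bar u$ tends to~$\sign(\alpha-\beta)$ along every ray from the origin that is not contained in~$\mathscr C$. Every open half-space through the origin contains rays of both kinds, so~$\bar u$ is not one-dimensional. The strong maximum principle gives~$|\bar u|<1$, and~(ii) is proved.

\emph{Step 4.} Fix a point~$x_0$ with~$v(x_0)<0$, and~$T$ with~$U_*(T)>1-\delta_0$. The continuous function
$$
h\longmapsto\min\{u_{R,h}(0,T),\,u_{R,h}(x_0,T)\}
$$
equals~$U_*(T)$ at~$h=0$. It is negative for some large~$h$, because~$\bar u_R(x_0)\le v(x_0)<0$. We choose~$h=h_R$ at which it equals~$1-\delta_0$, and let~$R\to+\infty$. Along a subsequence, $u_{R,h_R}$ converges to a class~A minimizer~$u$. It is non-decreasing in~$y$, has the symmetries of Step~1, and satisfies
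\begin{equation}\label{norm}
\min\{u(0,T),\,u(x_0,T)\}=1-\delta_0 .
\end{equation}
By~\eqref{sym}, $u(0,0)=0<u(0,T)$. The strong maximum principle then gives~$\partial_yu>0$, and so~$|u|<1$.

Suppose that~$u$ is one-dimensional. By invariance, $\nabla u(0)$ is parallel to~$e_N$, so~$u$ is an odd increasing function of~$y$. Its limit at~$+\infty$ is a zero of~$W'$ in~$[1-\delta_0,1]$, and hence equals~$1$. By the uniqueness of the layer, $u=U_*$. This contradicts~\eqref{norm} and proves~(i). \qed

\section{Proof of Theorem~\ref{thm1}}\label{sec1}

Here~$m=2$. For~$\lambda=\kappa-D$, definition~\eqref{N} becomes
\begin{equation}\label{ND}
\NN[\kappa-D]=\DD\varphi-(\lambda Y-X)D'-DY+\varphi''D\,(1-2\kappa^2+\kappa D),
\end{equation}
where
$$
\DD\varphi:=\kappa Y-X-\kappa(1-\kappa^2)\varphi''=\kappa\varphi-(1+\kappa^2)\varphi'-\kappa(1-\kappa^2)\varphi''.
$$
The choice~$D=0$ corresponds to the hyperboloid~$|x''|^2-|x'|^2=1$.

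\subsection{The critical profile}

Take for~$J$ the uniform measure on the torus~$\{|z'|=|z''|=1/4\}$. The profile of~$Z_J$ is then a positive multiple of
$$
\varphi_0(\kappa):=\frac1{2\pi}\int_0^{2\pi}|1+\kappa e^{it}|\,dt=\sum_{j\ge0}a_j\kappa^{2j},\qquad a_j:=\binom{1/2}{j}^2,
$$
the series being valid for~$\kappa\le1$. We have~$(2j+2)^2a_{j+1}=(2j-1)^2a_j$ and~$a_j\asymp(1+j)^{-3}$. Therefore, on~$[0,1)$,
\begin{equation}\label{phi0}
\DD\varphi_0=0,\qquad\varphi_0''\mbox{ is positive and increasing},\qquad\varphi_0''\asymp\log\frac2{1-\kappa}.
\end{equation}
So the hyperboloid is stationary for~$\varphi_0$. The effect of a perturbation will be decided by the sign of the linear functional
$$
\Phi(\varphi):=-\frac{\varphi(1)}2+3\int_0^1\frac{\kappa\,\hat\varphi(\kappa)}{(1-\kappa^2)^{5/2}}\,d\kappa,\qquad\hat\varphi(\kappa):=\varphi(\kappa)-\frac{1+\kappa}2\varphi(1).
$$
For the profile of an invariant norm, convexity gives~$\hat\varphi\ge0$. By Fatou's lemma, $\Phi$ is lower semicontinuous under uniform convergence of such profiles.

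If the norm is smooth, then~$\hat\varphi=O((1-\kappa)^2)$. Integrating by parts twice, and using~$\DD(1+\kappa)=\kappa-1$ and~$\int_0^1(1-\kappa)(1-\kappa^2)^{-3/2}d\kappa=1$, we find
\begin{equation}\label{PhiD}
\Phi(\varphi)=\int_0^1(1-\kappa^2)^{-3/2}\,\DD\varphi\,d\kappa .
\end{equation}

\subsection{A favourable perturbation}

\begin{lem}\label{good}
There are~$\varepsilon>0$ and an invariant function~$0\le J_1\in C_c^\infty(\R^4)$, supported in~$\overline{B_{11/10}}$, with the following properties. The norm
$$
T(p):=\min_{h\ge0}\{\varepsilon h+Z_{J_1}(p,h)\}
$$
is smooth away from the origin, the minimum is attained at some~$h(p)\ge\frac35|p|$, and the profile~$\varphi_1$ of~$3Z_{J_1}+4T$ satisfies~$\Phi(\varphi_1)>0$.
\end{lem}

\begin{proof}
We first replace~$J_1$ with the measure that gives uniform mass~$\pi/2$ to the unit circle of each factor~$\R^2$. Then~$Z_{J_1}$ has profile~$1+\kappa$, and~$\Phi(1+\kappa)=-1$.

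The number~$T(p)$ is the largest integral of~$|p\cdot z|$ over a portion of the measure having mass~$\varepsilon$. So the profile of~$T$ on~$[0,1]$ is
$$
\varphi_T(\kappa)=\max_{0\le t\le\varepsilon}\{\kappa\sin t+\sin(\varepsilon-t)\}=\sqrt{\sin^2\varepsilon+(\kappa-\cos\varepsilon)_+^2}.
$$
As~$\varepsilon\to0$, we have~$\varphi_T(1)=2\sin(\varepsilon/2)\to0$ and
$$
\varepsilon^{-3}\hat\varphi_T(1-\varepsilon^2t)\longrightarrow\begin{cases}t^2/2&\mbox{if }0\le t\le1/2,\\ t/2-1/8&\mbox{if }t\ge1/2.\end{cases}
$$
By Fatou's lemma,
$$
\liminf_{\varepsilon\to0}\Phi(\varphi_T)\ge\frac3{2^{5/2}}\bigg(\int_0^{1/2}\frac{dt}{2\sqrt t}+\int_{1/2}^{+\infty}\Big(\frac t2-\frac18\Big)\frac{dt}{t^{5/2}}\bigg)=\frac3{2^{5/2}}\cdot\frac{4\sqrt2}3=1 .
$$
Hence~$\Phi(\varphi_1)\ge-3+4-o(1)$, which is positive for small~$\varepsilon$. We fix such an~$\varepsilon<1/2$. For~$|p|=1$, the set~$\{|p\cdot z|>3/5\}$ has mass at least~$\arccos(3\sqrt2/5)>1/2$.

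Now we approximate the measure weakly by smooth invariant densities that are positive exactly in~$B_{11/10}$. The profiles converge uniformly, so~$\Phi(\varphi_1)>0$ persists by lower semicontinuity. The minimum point~$h(p)$ is determined by~$\int_{\{|p\cdot z|>h\}}J_1=\varepsilon$. It is at least~$\frac35|p|$ for a close enough approximation, and it is smooth by the implicit function theorem.
\end{proof}

The coefficients~$3$ and~$4$ are the number of steps of the layer and the number of ordered pairs of adjacent steps. With two steps both would equal~$2$, and the computation would give no gain.

\begin{lem}\label{super}
If~$\delta>0$ is small, then~$\varphi:=\varphi_0+\delta\varphi_1$ satisfies condition~{\rm(b)} of Lemma~\ref{crit} with~$a=1/4$.
\end{lem}

\begin{proof}
Write~$k:=1-\kappa$ and~$\Phi_1:=\Phi(\varphi_1)>0$. We first fix~$\kappa_0=1-k_0$ close to~$1$, and then take~$\delta\le1$ small. We define~$\lambda=\kappa-D$ on three consecutive intervals.

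\emph{Step 1.} Let
$$
P:=\frac{\kappa Y_0-X_0}{(1-\kappa^2)^{3/2}}=\frac{\kappa\varphi_0''}{\sqrt{1-\kappa^2}},\qquad I(\kappa):=\int_0^\kappa\frac{\DD\varphi_1(t)}{(1-t^2)^{3/2}}\,dt .
$$
From~\eqref{phi0} we get~$P'=(1-\kappa^2)^{-3/2}\big(Y_0-(1-2\kappa^2)\varphi_0''\big)$. On~$[0,\kappa_0]$ we set
$$
D:=\frac\delta P\Big(I-\frac{\Phi_1}2\kappa^2\Big),
$$
which is smooth and vanishes at~$0$. By~\eqref{ND},
$$
(1-\kappa^2)^{-3/2}\NN[\lambda]=\delta I'-(PD)'+O(\delta^2\kappa)=\delta\Phi_1\kappa+O(\delta^2\kappa),
$$
with constants depending on~$\kappa_0$. So~$\NN[\lambda]\ge c\kappa$ and~$\lambda Y-X\ge c\kappa$ on~$[0,\kappa_0]$, if~$\delta$ is small. By~\eqref{PhiD}, for~$k_0$ small we also have
\begin{equation}\label{D0}
D(\kappa_0)\ge\frac{\delta\Phi_1}{4P(\kappa_0)} .
\end{equation}

\emph{Step 2.} From now on, $o(1)$ denotes quantities that tend to zero with~$k_0$, uniformly for~$\kappa\in[\kappa_0,1)$ and~$\delta\le1$. By~\eqref{YE} and~\eqref{phi0},
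\begin{equation}\label{Easy}
YE\ge(2-o(1))\,k\varphi'',\qquad E\asymp k\log(1/k).
\end{equation}
In particular, $k+D<\frac3{10}E$ at~$\kappa_0$, if~$k_0$ and then~$\delta$ are small. For~$\kappa\ge\kappa_0$ we put~$D:=D(\kappa_0)(k/k_0)^{3/4}$, up to the first point~$\kappa_*$ at which~$k+D=\frac3{10}E$. By~\eqref{Easy}, such a point exists and~$\kappa_*<1$.

On~$[\kappa_0,\kappa_*]$ we have~$\lambda Y-X\ge\frac7{10}YE$ and~$-D'=3D/(4k)$. Moreover, $|\DD\varphi|\le C\delta k$, because~$\DD\varphi_1(1)=0$. Hence~\eqref{ND} gives
$$
\NN[\lambda]\ge D\Big(\Big(\frac{21}{20}-1-o(1)\Big)\varphi''-Y-\frac{C\delta k}D\Big).
$$
By~\eqref{D0}, $\delta k/D\le Ck_0P(\kappa_0)=o(1)$. Since~$Y$ is bounded and~$\varphi''\to+\infty$ as~$\kappa\to1$, we conclude that~$\NN[\lambda]>0$ on this interval for small~$k_0$.

\emph{Step 3.} On~$[\kappa_*,1)$ we take~$\lambda:=1-\frac3{10}E$. Here~$q_{3/10}=3/25$ and~$k/E=o(1)$, so~\eqref{trap} gives~$\NN[\lambda]>0$. As~$\lambda<1-E/4$ on this interval, every~$\kappa_1\in(\kappa_*,1)$ is admissible.
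\end{proof}

\subsection{Conclusion}

Fix~$\delta$ as in Lemma~\ref{super}. Let~$\pi_j$ be smooth symmetric probability densities on~$(0,+\infty)^2$ whose supports shrink to~$(1,1)$. We average the uniform measures on the tori~$\{|z'|=t_1/4,\ |z''|=t_2/4\}$ against~$\pi_j$. After multiplication by a fixed constant, this gives smooth invariant functions~$J^j\ge0$, supported in~$B_{1/2}$, such that~$3Z_{J^j}$ has profile
\begin{equation}\label{avg}
\varphi_0^j(\kappa)=\iint t_2\,\varphi_0(t_1\kappa/t_2)\,\pi_j(t_1,t_2)\,dt_1\,dt_2 .
\end{equation}
Then~$\varphi_0^j\to\varphi_0$ uniformly on~$[0,1]$. By~\eqref{phi0} and symmetry, $(\varphi_0^j)''(\kappa)\to+\infty$ as~$j\to\infty$ and~$\kappa\to1$.

We apply Proposition~\ref{limit}(ii) to~$J:=J^j+\delta J_1$, with~$\delta\varepsilon$ in place of~$\varepsilon$. At~$h=h(p)$ we have~$Z_{J^j}(p,h)=0$ and~$Z_J(p,2h)=0$. So the minimum in that proposition equals~$4\delta T(p)$, and the profile of~$9\sigma_\ell$ tends to~$\varphi_0^j+\delta\varphi_1$.

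Choose~$\ell=\ell_j$ large enough, and call~$\varphi^j$ the profile of~$9\sigma_{\ell_j}$. Then
$$
\varphi^j\to\varphi_0+\delta\varphi_1\quad\mbox{uniformly},\qquad(\varphi^j)''\ge(\varphi_0^j)''-1\quad\mbox{on }[0,1].
$$
Since~$q_{1/4}=1/8>0$, both hypotheses of Lemma~\ref{crit} hold; constant factors in the profiles are immaterial. Thus, for a large~$j$, the kernel~$K_{\ell_j}$ and the potential~\eqref{Wtau} have a surface tension with a strict leaf. This is so for any prescribed~$c_K$, and~$\ell_j$ may be taken as large as we wish.

For~$N\ge5$, write~$z=(\bar z,\tilde z)\in\R^4\times\R^{N-4}$, fix an even probability density~$\xi\in C_c^\infty(\R^{N-4})$, and set
\begin{equation}\label{Kfinal}
K(z):=|z|^{-N-2s}+\ell_j^{-n-\frac12}J(\bar z/\ell_j)\,\xi(\tilde z).
\end{equation}
Its marginal~$\bar K$ is~$K_{\ell_j}$, with~$c_K$ depending only on~$N$ and~$s$. Theorem~\ref{thm3}(i) gives the required solution. For~$N=4$ we apply Theorem~\ref{thm3}(ii) in~$\R^5$, normalizing the singular part so that its marginal is~$|z|^{-4-2s}$. \qed

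\section{Proof of Theorem~\ref{thm2}}\label{sec2}

Now~$m=3$. Take for~$J$ the uniform measure on~$S^2\times S^2$. The coordinate of a uniform point of~$S^2$ is uniform in~$[-1,1]$, so the profile of~$Z_J$ is a positive multiple of
$$
\varphi(\kappa)=3+\kappa^2\quad\mbox{for }\kappa\le1,\qquad\varphi(\kappa)=3\kappa+1/\kappa\quad\mbox{for }\kappa\ge1 .
$$
This function is of class~$C^2$, so its averages as in~\eqref{avg} converge to it in~$C^2([0,1])$. By Proposition~\ref{limit}(i), for the given~$W$ we find kernels of the form~\eqref{Kell}, with arbitrarily small perturbations, whose normalized profiles satisfy~$\varphi_j\to\varphi$ and~$\varphi_j''\ge2-o(1)$ uniformly on~$[0,1]$.

We apply Lemma~\ref{crit} with~$a=3/8$. Then~$q_a=9/16$ and~$\varphi(1)/(4q_a)=16/9<2$, which is condition~(a).

For condition~(b), note that~$X=2\kappa$ and~$Y=3-\kappa^2$. For~$\lambda:=\kappa+\delta\kappa(1-\kappa^2)$, with~$\delta>0$, we have~$\lambda Y-X\ge\kappa(1-\kappa^2)$ and
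$$
\NN[\lambda]=2\delta\,\kappa(1-\kappa^2)\big(3-2\kappa^2+O(\delta)\big),\qquad\lim_{\kappa\to1}\frac{1-\lambda}E=\frac{1-2\delta}2 .
$$
For small~$\delta$ the last bracket is positive and the limit exceeds~$3/8$, so~(b) holds.

Hence~$\varphi_j$ admits a strict leaf for large~$j$. We define~$K$ as in~\eqref{Kfinal}, with~$n=6$, and conclude by Theorem~\ref{thm3} as before. \qed

\end{document}
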